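\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\AI}{AI}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
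\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vp}{\varphi}
\newcommand{\s}{\simeq}

\begin{document}

\title[On global multiplicity of cuspidal $L$-packets]{On finiteness of global multiplicity of cuspidal $L$-packets of $\SL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the global multiplicity of a cuspidal $L$-packet of $\SL_n$ over a number field is finite for every $n$, and we bound it by an explicit power of the adjoint conductor. This settles the finiteness part of a conjecture of Lapid. It follows from a stronger statement: the adjoint Satake parameters of a cuspidal representation of $\GL_n$ determine its twist class up to finitely many possibilities. For packets induced from $\GL_2$ through a cyclic extension we also obtain the conjectured bound in terms of $n$ alone.
\end{abstract}

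\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{intro}

Labesse and Langlands \cite{ll} reduced the multiplicity problem for cusp forms on $\SL_2$ to a question about $\GL_2$: if two cuspidal representations are twists of each other locally, are they so globally? Ramakrishnan \cite{ram} showed that they are. For $\SL_n$ with $n \geq 3$, Blasius \cite{bla} found that multiplicity one fails, and that distinct $L$-packets can agree at almost all places. Lapid \cite{lap} measured both phenomena by a single number, the \textit{global multiplicity} of an $L$-packet. He studied it for packets induced from elliptic tori, and conjectured that it is always finite and is bounded in terms of $n$ (\cite[Conjecture 1]{lap}; see also \cite[Section 9]{am}). Takanashi \cite{tak} has recently proved the conjecture for $n=3$ by determining the fibres of Gan's adjoint lifting \cite{gan}, which is constructed through triality. For $n \geq 4$ the adjoint lifting is not known, and to our knowledge even the finiteness of the global multiplicity has remained open. The lack of control over the fibres of the adjoint lifting is also an obstacle in analytic number theory \cite{hut}.

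In this paper we establish the finiteness, with an explicit bound, for all $n$ and all number fields. No local condition is imposed, and no algebraicity or temperedness is assumed.

More precisely, let $F$ be a number field and let $\pi$ be a unitary cuspidal representation of $\GL_n(\A_F)$, $n \geq 2$, with local $L$-parameters $\vp_v$. Put $\Ad \vp_v = \vp_v \otimes \vp_v^\vee$, and write $[\pi]$ for the class of $\pi$ modulo twists by Hecke characters. The global multiplicity of the $L$-packet of $\SL_n$ defined by $\pi$ is
\[
\cM(\pi) := \big| \{ [\pi'] : \pi'_v \text{ is a character twist of } \pi_v \text{ for almost all } v \} \big|.
\]
The classes counted here lie in the adjoint fibre
\[
\cF(\pi) := \{ [\pi'] : \Ad \vp'_v \s \Ad \vp_v \text{ for almost all } v \}.
\]
In both definitions the finite set of exceptional places may depend on $\pi'$, and nothing is prescribed at those places. The finite dimensionality of spaces of cusp forms therefore does not apply directly.

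We attach to $[\pi]$ a modified adjoint conductor $C^*(\pi)$, which is at most a constant multiple of the analytic conductor $C(\pi \times \pi^\vee)$. It has two properties. First, there is a Hecke character $\chi$ such that
\begin{equation} \label{twist intro}
C(\pi \otimes \chi) \ll_{n,F} C^*(\pi)^{\frac{n}{2n-2}}
\end{equation}
(Proposition \ref{global twist}). Second, it is constant on adjoint fibres:
\begin{equation} \label{invariance intro}
C^*(\pi') = C^*(\pi) \quad \text{for all } [\pi'] \in \cF(\pi)
\end{equation}
(Theorem \ref{thm 2}). On the way to \eqref{invariance intro} we show that, at \textit{every} finite place, nearly equivalent cuspidal $L$-packets have the same cardinality and are simultaneously unramified, supercuspidal, discrete, or tempered (Theorem \ref{thm 1}). From \eqref{twist intro} and \eqref{invariance intro} we obtain
\begin{equation} \label{main intro}
\cM(\pi) \leq |\cF(\pi)| \ll_{n,F,\epsilon} C(\pi \times \pi^\vee)^{\frac{n^2}{n-1}+\epsilon}
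\end{equation}
(Theorem \ref{main thm}). The finiteness persists if only the Dirichlet series $L(s,\pi \times \pi^\vee)$ is prescribed (Proposition \ref{series}), and it extends to the discrete spectrum of all inner forms (Corollary \ref{inner}).

We do not prove the uniform part of Lapid's conjecture in general, since the right-hand side of \eqref{main intro} depends on $\pi$ and $F$. We do prove it when $n$ is even and $\pi$ is automorphically induced from $\GL_2$ over a cyclic extension of degree $n/2$. In that case
\begin{equation} \label{uniform intro}
\cM(\pi) \leq |\cF(\pi)| \leq 16\, n^{16}
\end{equation}
(Theorem \ref{uniform thm}). This covers every endoscopic cuspidal $L$-packet of $\SL_4$.

The recovery of missing local factors from a pair of functional equations is classical; see Deligne and Serre \cite{ds} and, for its combination with highly ramified twists, Henniart \cite{he10}. Here the method returns only part of the adjoint parameter. The point is that this part, together with unitarity, already controls the ramification of $\pi'$ up to twist. For the numerical bound we use a conductor inequality of Bushnell and Henniart \cite{bh} and the count of cusp forms due to Brumley, Thorner, and Zaman \cite{btz}.

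Section \ref{background} fixes notation and states the results we quote. Section \ref{twisting} treats conductors of twists, locally and then globally, and proves \eqref{twist intro}. Section \ref{main} proves \eqref{invariance intro}, \eqref{main intro}, and \eqref{uniform intro}. Appendix \ref{examples} contains two examples.

\section{Notation and background} \label{background}

\subsection{Conventions}
Throughout, $F$ is a number field of degree $d$ with ring of ad\`eles $\A$, and $n \geq 2$. For a finite place $v$ we write $\cO_v$, $\mathfrak p_v$, $q_v$ for the ring of integers of $F_v$, its maximal ideal, and the order of its residue field. For $v \mid \infty$ we put $d_v=[F_v:\RR]$. Characters of $F_v^\times$ are identified with characters of the Weil group $W_{F_v}$. Local constants are taken with respect to the standard additive character $\psi_\QQ \circ \mathrm{Tr}_{F/\QQ}$, so that archimedean $\varepsilon$-factors are constant. As usual, $\Gamma_\RR(s)=\pi^{-s/2}\Gamma(s/2)$. Implied constants may depend on $n$ and $F$.

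Let $\cA_n(F)$ be the set of unitary cuspidal automorphic representations of $\GL_n(\A)$. Let $\cI_n(F) \supset \cA_n(F)$ be the set of isobaric sums of unitary cuspidal representations of total degree $n$. Hecke characters are assumed unitary. Objects attached to a second representation $\pi'$ carry a prime.

\subsection{Local and global multiplicities} \label{def mult}
For a finite place $v$, the $L$-packet $\Pi_{\pi_v}$ is the set of irreducible constituents of the restriction of $\pi_v$ to $\SL_n(F_v)$. By \cite{gk, tad92}, this restriction is multiplicity free, two representations define the same packet exactly when they are twists of each other, and
\begin{equation} \label{packet size}
|\Pi_{\pi_v}| = |I(\pi_v)|, \qquad I(\pi_v):=\{\mu : \pi_v \otimes \mu \s \pi_v\}.
\end{equation}

Every cuspidal representation $\sigma$ of $\SL_n(\A)$ occurs in the restriction of some $\pi \in \cA_n(F)$. Its multiplicity in the cuspidal spectrum is the number of classes $[\pi']$, $\pi' \in \cA_n(F)$, such that $\pi'_v$ is a twist of $\pi_v$ for \textit{all} $v$ \cite[Section 2]{lap}. Thus $\cM(\pi)$ is the sum of these multiplicities over all $L$-packets nearly equivalent to that of $\sigma$. In particular, $\cM(\pi)$ is finite if and only if there are finitely many such packets.

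\subsection{$L$-parameters and local factors} \label{parameters}
Let $v$ be finite, with inertia group $I_v$. An $L$-parameter is a Weil--Deligne representation $\vp=(r,N)$, where $r$ is a semisimple representation of $W_{F_v}$ and $r(w)Nr(w)^{-1}=|w|N$. Its Artin and Swan exponents are related by
\begin{equation} \label{artin swan}
a(\vp) = \Sw(r) + \dim r - \dim (\ker N)^{I_v}.
\end{equation}
The factor
\[
\gamma(s,\vp)=\varepsilon(s,\vp)L(1-s,\vp^\vee)/L(s,\vp)
\]
depends only on $r$ (see \cite[Section 4.1]{tate}). For semisimple representations $V_1, V_2$ of $W_{F_v}$ we put $\langle V_1,V_2\rangle=\dim\Hom_{W_{F_v}}(V_1,V_2)$.

We call $\vp$ \textit{essentially unramified} if $N=0$ and $r(I_v)$ consists of scalars. In that case $r$ is a sum of characters which agree on $I_v$, so $\vp \otimes \mu$ is unramified for some unitary character $\mu$.

If $v \mid \infty$, then $L(s,\vp)=\prod_j \Gamma_\RR(s+a_j)$ with $d_v \dim\vp$ factors, and we put $C(\vp)=\prod_j(1+|a_j|)$. If $v$ is finite, we put $C(\vp)=q_v^{a(\vp)}$.

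Now let $\pi \in \cI_n(F)$, with parameters $\vp_v$, written $(r_v,N_v)$ for finite $v$. We set
\[
C(\pi)=\prod_v C(\vp_v), \qquad C(\pi\times\pi^\vee)=\prod_v C(\Ad\vp_v).
\]
Let $R(\pi)$ be the finite set of finite places where $\vp_v$ is not essentially unramified. Each $\pi_v$ is generic and unitary. Hence, by \cite{js, tad86, vog}, the dual of $\vp_v$ is isomorphic to its complex conjugate, and
\begin{equation} \label{half}
\vp_v = \bigoplus_i \delta_i \otimes |\cdot|^{e_i}, \qquad e_i \in \RR, \quad |e_i|<\tfrac12,
\end{equation}
where the $\delta_i$ are parameters of unitary discrete series representations. It follows that $L(s,\Ad\vp_v)$ has no pole in $\re s \geq 1$. For finite $v$ it also follows that
\begin{equation} \label{monodromy}
N_v \neq 0 \iff \langle\, |\cdot|, \Ad r_v \rangle \neq 0.
\end{equation}
Indeed, a non-zero $N_v$ spans a copy of $|\cdot|$ in $\Ad r_v$. If $N_v=0$, then $\Ad r_v$ is a sum of bounded representations twisted by $|\cdot|^{e_i-e_j}$, and $|e_i-e_j|<1$.

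For a Hecke character $\chi$, the product
\[
\Lambda(s,\pi,\chi):=\prod_v L(s,\Ad\vp_v\otimes\chi_v)
\]
is the completed Rankin--Selberg $L$-function of $(\pi\otimes\chi) \times \pi^\vee$ \cite{ht, he00}. It is therefore meromorphic on $\CC$, and by \cite{jpss, sha, mw} it satisfies
\begin{equation} \label{fe}
\Lambda(s,\pi,\chi)=\Big(\prod_v \varepsilon(s,\Ad\vp_v\otimes\chi_v)\Big)\Lambda(1-s,\pi,\chi^{-1}).
\end{equation}

\subsection{Three known theorems}
In the first two statements $v$ is a finite place and the representations are semisimple.

\begin{thm}[{\cite[Lemme 4.16]{del}}] \label{deligne}
Let $V, V'$ be representations of $W_{F_v}$ with the same dimension and determinant. Then $\gamma(s,V\otimes\mu)=\gamma(s,V'\otimes\mu)$ for every character $\mu$ of sufficiently large conductor.
\end{thm}

\begin{thm}[{\cite[Theorem AS]{bh}}] \label{bushnell henniart}
Let $r$ be an $n$-dimensional representation of $W_{F_v}$ with $\Sw(r)\leq\Sw(r\otimes\mu)$ for all characters $\mu$. Then $\Sw(r)\leq\frac2n\Sw(r\otimes r^\vee)$.
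\end{thm}

We call $\pi \in \cA_n(F)$ \textit{normalized} if its central character is trivial on $\RR_{>0}$, embedded diagonally at the archimedean places.

\begin{thm}[{\cite[Theorem A.1]{btz}}] \label{count}
For $Q \geq 1$ and $\epsilon>0$, the number of normalized $\pi\in\cA_n(F)$ with $C(\pi)\leq Q$ is $O_\epsilon(Q^{2n+\epsilon})$.
\end{thm}

The various normalizations of $C(\pi)$ in the literature differ by factors bounded in terms of $n$ and $F$, so the choice does not affect this statement.

\section{On twisting of representations} \label{twisting}
We show that a representation with small adjoint conductor has a twist with small conductor. Throughout this section we put
\[
\kappa := \frac{n}{2n-2}.
\]
Note that $\kappa \geq 2/n$, because $(n-2)^2 \geq 0$.

\subsection{Twisting over local fields}

\begin{lm} \label{finite twist}
Let $v$ be finite, and let $\vp=(r,N)$ be an $n$-dimensional parameter which is not essentially unramified. Then
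\[
\Sw(\Ad r)+2n-2 \leq a(\Ad\vp),
\]
and there is a unitary character $\mu$ with
\[
a(\vp\otimes\mu)\leq\kappa\big(\Sw(\Ad r)+2n-2\big).
\]
\end{lm}

\begin{proof}
Either $N$ or some element of $r(I_v)$ is a non-scalar matrix. The centralizer of such a matrix has codimension at least $2n-2$ in $M_n(\CC)$, and it contains $(\ker \mathrm{ad}\,N)^{I_v}$. The first inequality now follows from \eqref{artin swan}.

Choose $\mu$ minimizing $\Sw(r\otimes\mu)$. Only $\mu|_{\cO_v^\times}$ matters, so we may take $\mu$ unitary. By \eqref{artin swan} and Theorem \ref{bushnell henniart},
\[
a(\vp\otimes\mu)\leq\Sw(r\otimes\mu)+n\leq\tfrac2n\Sw(\Ad r)+n\leq\kappa\big(\Sw(\Ad r)+2n-2\big). \qedhere
\]
\end{proof}

\begin{lm} \label{infinite twist}
Let $v\mid\infty$, and let $\vp$ be the parameter of a generic unitary representation of $\GL_n(F_v)$. There is a unitary character $\mu$ of $F_v^\times$ such that $\det(\vp\otimes\mu)$ is trivial on $\RR_{>0}$ and
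\[
C(\vp\otimes\mu)\ll C(\Ad\vp)^\kappa.
\]
\end{lm}

\begin{proof}
The restriction of $\vp$ to $\CC^\times\subset W_{F_v}$ is a sum of characters
\[
z \longmapsto \big(z/\sqrt{z\bar z}\,\big)^{k_j}(z\bar z)^{e_j+it_j}, \qquad 1 \leq j \leq n,
\]
with $k_j\in\ZZ$, $t_j\in\RR$, $|e_j|<1/2$, and $\sum_j e_j=0$. Put $x_j=(k_j,t_j)\in\RR^2$. The formulas for archimedean $L$-factors \cite[Section 3]{tate} give
\begin{equation} \label{arch conductor}
C(\vp)\asymp\prod_j(1+\|x_j\|)^{d_v},\qquad
C(\Ad\vp)\asymp\prod_{j,l}(1+\|x_j-x_l\|)^{d_v}.
\end{equation}

Let $\Delta=\max_{j,l}\|x_j-x_l\|$, attained say at $(j,l)=(1,2)$. Each $x_j$ with $j \geq 3$ is at distance at least $\Delta/2$ from $x_1$ or from $x_2$. So at least $2n-2$ ordered pairs are at distance at least $\Delta/2$, and
\[
C(\Ad\vp)\gg(1+\Delta)^{(2n-2)d_v}.
\]

Let $\bar t$ be the mean of the $t_j$. If $v$ is complex, choose $\mu$ so that twisting by it subtracts $(k_1,\bar t)$ from every $x_j$. If $v$ is real, take $\mu=|\cdot|^{-i\bar t}$, which subtracts $(0,\bar t)$. In the real case the multiset $\{x_j\}$ is stable under $(k,t)\mapsto(-k,t)$, so $|k_j|\leq\Delta/2$. In both cases the new points have norm at most $2\Delta$, and their second coordinates sum to zero. Hence $\det(\vp\otimes\mu)$ is trivial on $\RR_{>0}$, and \eqref{arch conductor} gives $C(\vp\otimes\mu)\ll(1+\Delta)^{nd_v}$.
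\end{proof}

\subsection{Twisting over number fields}
Fix a finite place $u$ such that no root of unity of $F$ other than $1$ lies in $1+\mathfrak p_u$.

\begin{lm} \label{globalize}
There is a constant $T_F$ with the following property. Let unitary characters $\mu_v$ of $F_v^\times$ be given for all $v$, almost all of them unramified. Then there is a Hecke character $\chi$ such that $\chi_v\mu_v^{-1}$ is
\begin{enumerate}
\item unramified, if $v$ is finite and $v \neq u$;
\item trivial on $1+\mathfrak p_u$, if $v=u$;
\item equal to $|\cdot|_v^{it_v}$ with $t_v \in \RR$ and $|t_v|\leq T_F$, if $v\mid\infty$.
\end{enumerate}
\end{lm}

\begin{proof}
Put
\[
U=\prod_{v\mid\infty}F_v^\times\times(1+\mathfrak p_u)\times\prod_{v\nmid\infty,\,v\neq u}\cO_v^\times, \qquad E=F^\times\cap U.
\]
The group $E$ is a torsion-free group of units. Hence $x\mapsto(\log|x|_v)_{v\mid\infty}$ embeds it as a discrete subgroup of a real vector space. Every unitary character of $E$ is therefore of the form $x\mapsto\prod_{v\mid\infty}|x|_v^{it_v}$, with $(t_v)$ in a bounded set depending only on $F$ and $u$.

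Choose $(t_v)$ in this set so that the character $\prod_v\mu_v\cdot\prod_{v\mid\infty}|\cdot|_v^{it_v}$ of $U$ is trivial on $E$. It defines a unitary character of the open subgroup $U/E$ of $\A^\times/F^\times$. Any unitary extension $\chi$ has the required properties.
\end{proof}

We now define the modified conductor. For $\pi\in\cA_n(F)$, write
\begin{equation} \label{arch factor}
\prod_{v\mid\infty}L(s,\Ad\vp_v)=\prod_{j=1}^{n^2d}\Gamma_\RR(s+a_j).
\end{equation}
We have $\re a_j>-1$ by \eqref{half}. Put $b_j=a_j$ if $\re a_j\geq0$, and $b_j=a_j+2$ otherwise. Define
\begin{equation} \label{def C*}
C^*(\pi):=\prod_{j=1}^{n^2d}(1+|b_j|)\prod_{v\in R(\pi)}q_v^{\Sw(\Ad r_v)+2n-2}.
\end{equation}
This number depends only on $[\pi]$, and Lemma \ref{finite twist} shows that
\begin{equation} \label{compare}
C^*(\pi)\ll C(\pi\times\pi^\vee).
\end{equation}

\begin{pro} \label{global twist}
Every $\pi\in\cA_n(F)$ has a normalized twist $\pi\otimes\chi$ with $C(\pi\otimes\chi)\ll C^*(\pi)^\kappa$. Consequently, for $Q \geq 1$ and $\epsilon>0$,
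\[
\big|\{[\pi] : \pi \in \cA_n(F),\ C^*(\pi)\leq Q\}\big|\ll_\epsilon Q^{\frac{n^2}{n-1}+\epsilon}.
\]
\end{pro}

\begin{proof}
Choose $\mu_v$ by Lemma \ref{finite twist} for $v\in R(\pi)$, and by Lemma \ref{infinite twist} for $v\mid\infty$. At the remaining places choose a unitary $\mu_v$ such that $\vp_v\otimes\mu_v$ is unramified, taking $\mu_v=1$ whenever possible. Since $1+|a_j|\asymp1+|b_j|$, we have
\[
\prod_vC(\vp_v\otimes\mu_v)\ll C^*(\pi)^\kappa.
\]

Let $\chi$ be given by Lemma \ref{globalize}. Replacing $\mu_v$ by $\chi_v$ does not change the conductor at finite $v\neq u$. At $u$ it preserves the Swan exponent, so it raises the Artin exponent by at most $n$. At $v\mid\infty$ it changes the conductor by a bounded factor.

The central character of $\pi\otimes\chi$ restricts to $y\mapsto y^{in\sum d_vt_v}$ on $\RR_{>0}$. We normalize it by a further twist by $|\cdot|^{-it_0}$, where $t_0=d^{-1}\sum d_vt_v$. As $|t_0|\leq T_F$, this again costs a bounded factor. This proves the first assertion. The second follows from Theorem \ref{count}, since $2n\kappa=n^2/(n-1)$.
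\end{proof}

\section{Global multiplicity for cuspidal representations} \label{main}
In Section \ref{two} we determine local invariants that are constant on $\cF(\pi)$. We deduce the finiteness statements in Section \ref{finiteness} and the uniform bound in Section \ref{revisited}.

\subsection{Two invariance theorems} \label{two}
We begin with two lemmas on $\gamma$-factors.

\begin{lm} \label{separate}
Let $G_1$ and $G_2$ be products of the same number of functions of the form $\Gamma_\RR(1-s+b)/\Gamma_\RR(s+a)$, with $a, b \in \CC$. Let $P$ be a finite set of primes, and for $p\in P$ let $H_p$ be a non-zero rational function of $p^{-s}$. If $(G_1/G_2)\prod_{p\in P}H_p$ is constant, then $G_1/G_2$ and all the $H_p$ are constant.
\end{lm}

\begin{proof}
The zeros and poles of $G_1/G_2$ lie in a horizontal strip of finite width. Those of $H_p$ form finitely many progressions $s_0+(2\pi i/\log p)\ZZ$. Two progressions belonging to different primes share at most one point. So if some $H_p$ had a zero or pole, it would have one that no other factor cancels. Hence $H_p=c_pp^{-m_ps}$ with $m_p\in\ZZ$.

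By Stirling's formula, the logarithmic derivative of $\Gamma_\RR(1-s+b)/\Gamma_\RR(s+a)$ at $s=\frac12+it$ is $-\log(t/2\pi)+o(1)$ as $t\to+\infty$. That of $G_1/G_2$ therefore tends to $0$. It follows that $\sum_p m_p\log p=0$, so every $m_p$ vanishes.
\end{proof}

\begin{lm} \label{read off}
Let $V,V'$ be semisimple representations of the Weil group of a $p$-adic field, of the same dimension. Suppose that $\gamma(s,V)/\gamma(s,V')$ is constant. Then $\langle\nu,V\rangle=\langle\nu,V'\rangle$ for every unramified character $\nu$. Moreover, $a(V)=a(V')$ and $\Sw(V)=\Sw(V')$.
\end{lm}

\begin{proof}
For $z \in \CC$ we have
\begin{equation} \label{order}
\ord_{s=z}\gamma(s,V)=\langle\,|\cdot|^{-z},V\rangle-\langle\,|\cdot|^{1-z},V\rangle.
\end{equation}
Thus the function $\nu\mapsto\langle\nu,V\rangle-\langle\nu,V'\rangle$ on unramified characters is invariant under $\nu \mapsto \nu|\cdot|$. It has finite support, and $|\cdot|$ has infinite order. So the function is zero.

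Hence $V$ and $V'$ have the same $L$-factors, as do their duals, and $\varepsilon(s,V)/\varepsilon(s,V')$ is constant. As the dimensions agree, this gives $a(V)=a(V')$. The spaces of inertia invariants have the same dimension, so \eqref{artin swan} gives the equality of Swan exponents.
\end{proof}

The next proposition is stated for isobaric sums, because we shall also apply it after base change.

\begin{pro} \label{characters}
Let $\pi,\pi'\in\cI_n(F)$ satisfy $\Ad\vp_v\s\Ad\vp'_v$ for almost all $v$. Then, for every finite place $v$ and every character $\mu$ of $F_v^\times$,
\[
\langle\mu,\Ad r_v\rangle=\langle\mu,\Ad r'_v\rangle, \qquad \Sw(\Ad r_v)=\Sw(\Ad r'_v).
\]
\end{pro}

\begin{proof}
Let $S$ be a finite set of places containing $v$, the archimedean places, and all places where the adjoint parameters differ. Divide the functional equation \eqref{fe} for $\pi$ by that for $\pi'$. The factors outside $S$ cancel, whatever the ramification of $\chi$ there. So for every Hecke character $\chi$,
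\begin{equation} \label{quotient}
\prod_{w\in S}\frac{\gamma(s,\Ad\vp_w\otimes\chi_w)}{\gamma(s,\Ad\vp'_w\otimes\chi_w)}=1.
\end{equation}

The compact group $\prod_{w\in S,\,w\nmid\infty}\cO_w^\times$ embeds in $\A^\times/F^\times$, so each of its characters extends to a Hecke character. We may thus choose $\chi$ with $\chi_v\mu$ unramified and with $\chi_w$ of arbitrarily large conductor at all other finite $w\in S$. The representations $\Ad r_w$ and $\Ad r'_w$ have dimension $n^2$ and trivial determinant. By Theorem \ref{deligne}, we can therefore arrange that those places contribute $1$ to \eqref{quotient}.

Lemma \ref{separate} now shows that the factor at $v$ is constant. Apply Lemma \ref{read off} to $\Ad r_v\otimes\chi_v$ and $\Ad r'_v\otimes\chi_v$, with $\nu=\mu\chi_v$. This gives the first equality. For $\mu=1$ the character $\chi_v$ is unramified, and the same lemma gives the second.
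\end{proof}

The first invariance theorem concerns the finite places.

\begin{thm} \label{thm 1}
Let $\pi\in\cA_n(F)$ and $[\pi']\in\cF(\pi)$. For every finite place $v$, the following hold.
\begin{enumerate}
\item $v\in R(\pi)$ if and only if $v\in R(\pi')$.
\item $I(\pi_v)=I(\pi'_v)$. In particular, $|\Pi_{\pi_v}|=|\Pi_{\pi'_v}|$.
\item $\pi_v$ is supercuspidal (resp.\ in the discrete series) if and only if $\pi'_v$ is.
\item $\pi_v$ is tempered if and only if $\pi'_v$ is.
\end{enumerate}
\end{thm}

\begin{proof}
For (1)--(3), it suffices by Proposition \ref{characters} to express each property through the numbers $\langle\mu,\Ad r_v\rangle$.

(1) The group $r_v(I_v)$ consists of scalars exactly when the unramified characters occur in $\Ad r_v$ with total multiplicity $n^2$. The vanishing of $N_v$ is detected by \eqref{monodromy}.

(2) A generic representation is determined by its supercuspidal support \cite{zel}. So $\mu\in I(\pi_v)$ if and only if $r_v\otimes\mu\s r_v$. Since $\langle r_v\otimes\mu,r_v\otimes\mu\rangle=\langle r_v,r_v\rangle$, the Cauchy--Schwarz inequality shows that this is equivalent to $\langle r_v\otimes\mu,r_v\rangle=\langle r_v,r_v\rangle$. The last condition reads $\langle\mu,\Ad r_v\rangle=\langle1,\Ad r_v\rangle$. The statement on packets follows from \eqref{packet size}.

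(3) The representation $\pi_v$ is supercuspidal exactly when $\langle1,\Ad r_v\rangle=1$. It is in the discrete series exactly when $\dim\End(\vp_v)=1$. This dimension is the order of the pole of $L(s,\Ad\vp_v)$ at $s=0$. As there is no pole at $s=1$, it equals $\ord_{s=0}\gamma(s,\Ad r_v)$, which is given by \eqref{order}.

(4) For an irreducible representation $\rho$ of $W_{F_v}$, let $e(\rho)$ be the real number such that $\rho\otimes|\cdot|^{-e(\rho)}$ is bounded. For $V=\bigoplus\rho_i$, put
\[
f_V(x)=\sum_i(\dim\rho_i)\,x^{e(\rho_i)}.
\]
This is an element of the group ring of $\RR$ over $\ZZ$, which is an integral domain. It is unchanged when $V$ is restricted to the Weil group of a finite extension. By unitarity $f_{r_v}(x^{-1})=f_{r_v}(x)$, so $f_{\Ad r_v}=f_{r_v}^2$. The same holds for $r'_v$.

Take a finite Galois extension of $F_v$ over which $r_v$ and $r'_v$ become unramified. It is the completion $K_w$ of a solvable Galois extension $K/F$ \cite[Lemma 4.1.2]{cht}. By \cite[Chapter 3, Theorems 4.2 and 5.1]{ac} and \cite[Lemma VII.2.6]{ht}, $\pi$ and $\pi'$ have base changes in $\cI_n(K)$, whose local parameters are obtained by restriction. The restrictions of $\Ad r_v$ and $\Ad r'_v$ to $W_{K_w}$ are sums of characters. They are therefore isomorphic, by Proposition \ref{characters} over $K$. Hence $f_{r_v}^2=f_{r'_v}^2$. The coefficients being non-negative, we get $f_{r_v}=f_{r'_v}$.

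Finally, the exponents of each $\delta_i$ in \eqref{half} lie in $\frac12\ZZ$, while $|e_i|<\frac12$. So $\pi_v$ is tempered if and only if all exponents in $f_{r_v}$ lie in $\frac12\ZZ$.
\end{proof}

To include the archimedean places we need one more lemma. Put $\gamma_\infty(s)=\prod_{v\mid\infty}\gamma(s,\Ad\vp_v)$.

\begin{lm} \label{arch read off}
The multiset $\{b_j\}$ in \eqref{def C*} is determined by the zeros of $\gamma_\infty$, counted with multiplicity.
\end{lm}

\begin{proof}
The adjoint parameters are self-dual. So, by \eqref{arch factor}, $\gamma_\infty(s)$ is a constant multiple of $\prod_j\Gamma_\RR(1-s+a_j)/\Gamma_\RR(s+a_j)$. Since $\re a_j>-1$, the numerator is holomorphic and non-zero for $\re s\leq0$. The zeros of $\gamma_\infty$ in this half-plane are thus the points $-b_j-2k$ with $k\in\ZZ_{\geq0}$.

Let $Z(s)$ be the order of $\gamma_\infty$ at $s$ if $\re s\leq0$, and let $Z(s)=0$ otherwise. Then a complex number $b$ occurs among the $b_j$ exactly $Z(-b)-Z(2-b)$ times.
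\end{proof}

\begin{thm} \label{thm 2}
If $\pi\in\cA_n(F)$ and $[\pi']\in\cF(\pi)$, then $C^*(\pi')=C^*(\pi)$.
\end{thm}

\begin{proof}
The non-archimedean parts of \eqref{def C*} agree, by Theorem \ref{thm 1}(1) and Proposition \ref{characters}. Take $\chi=1$ in \eqref{quotient} and group the finite places by residue characteristic. Lemma \ref{separate} shows that $\gamma_\infty/\gamma'_\infty$ is constant. By Lemma \ref{arch read off}, the archimedean parts agree as well.
\end{proof}

\begin{rem}
We do not claim that $\Ad\vp_v\s\Ad\vp'_v$ at all places, nor that $C(\pi\times\pi^\vee)$ itself is constant on $\cF(\pi)$. This is why we work with $C^*$. For $n=3$ both stronger statements follow from \cite[Theorem A]{tak}.
\end{rem}

\subsection{Finiteness and a multiplicity bound} \label{finiteness}

\begin{thm} \label{main thm}
Let $F$ be a number field, $n\geq2$, and $\pi\in\cA_n(F)$. The set $\cF(\pi)$ is finite, and for every $\epsilon>0$,
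\[
\cM(\pi)\leq|\cF(\pi)|\ll_{n,F,\epsilon}C(\pi\times\pi^\vee)^{\frac{n^2}{n-1}+\epsilon}.
\]
In particular, each near equivalence class in the cuspidal spectrum of $\SL_n$ meets only finitely many $L$-packets.
\end{thm}

\begin{proof}
Twisting does not change the adjoint parameter, so $\cM(\pi)\leq|\cF(\pi)|$. By Theorem \ref{thm 2}, every $[\pi']\in\cF(\pi)$ satisfies $C^*(\pi')=C^*(\pi)$. Apply Proposition \ref{global twist} with $Q=C^*(\pi)$, and then \eqref{compare}. The last assertion follows from Section \ref{def mult}.
\end{proof}

For finiteness alone, a single Dirichlet series suffices.

\begin{pro} \label{series}
Let $\pi\in\cA_n(F)$. There are only finitely many classes $[\pi']$, $\pi' \in \cA_n(F)$, such that
\[
\prod_{v\mid p}L(s,\Ad\vp'_v)=\prod_{v\mid p}L(s,\Ad\vp_v)
\]
for almost all rational primes $p$.
\end{pro}

\begin{proof}
Let $\pi'$ satisfy the condition. Dividing the two functional equations gives \eqref{quotient} with $\chi=1$, where $S$ consists of the places above $\infty$ and above any sufficiently large finite set of primes. For each prime $p$, put
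\[
V_p=\bigoplus_{v\mid p}\Ind_{W_{F_v}}^{W_{\QQ_p}}\Ad r_v.
\]
Then $\gamma(s,V_p)$ is a constant multiple of $\prod_{v\mid p}\gamma(s,\Ad\vp_v)$. By Lemma \ref{separate}, the quotient $\gamma_\infty/\gamma'_\infty$ and all the quotients $\gamma(s,V_p)/\gamma(s,V'_p)$ are constant. Lemma \ref{arch read off} gives $\{b'_j\}=\{b_j\}$.

Lemma \ref{read off} gives $a(V_p)=a(V'_p)$. The conductor formula for induced representations turns this into
\[
\prod_{v\mid p}q_v^{a(\Ad r'_v)}=\prod_{v\mid p}q_v^{a(\Ad r_v)}.
\]
The same lemma gives $\langle\,|\cdot|,V_p\rangle=\langle\,|\cdot|,V'_p\rangle$. By Frobenius reciprocity and \eqref{monodromy}, all $N'_v$ with $v\mid p$ vanish if all $N_v$ with $v \mid p$ do.

Hence every place of $R(\pi')$ has the same residue characteristic as some place of $R(\pi)$, and the exponents $\Sw(\Ad r'_v)\leq a(\Ad r'_v)$ are bounded in terms of $\pi$. So $C^*(\pi')$ is bounded in terms of $\pi$, and Proposition \ref{global twist} applies.
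\end{proof}

We next pass to inner forms and to residual representations.

\begin{cor} \label{inner}
Let $B$ be a central simple $F$-algebra of degree $n$. Let $\pi$ be a discrete automorphic representation of $(B\otimes_F\A)^\times$ with unitary central character. Up to twist, there are only finitely many such representations $\pi'$ whose adjoint Satake parameters agree with those of $\pi$ at almost all places.
\end{cor}

\begin{proof}
The Jacquet--Langlands transfer to the discrete spectrum of $\GL_n$ is injective, commutes with twists, and preserves the components at split places \cite{bad, br}. So we may assume $B=M_n(F)$.

By \cite{mw}, $\pi$ is the discrete representation attached to a divisor $k$ of $n$ and some $\tau\in\cA_{n/k}(F)$, and this parametrization commutes with twists. Regard multisets of eigenvalues as elements of the group ring $\ZZ[\CC^\times]$. At almost all $v$, the adjoint Satake parameter of $\pi$ is
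\[
\alpha_v\cdot\sum_{j,l=1}^k[q_v^{\,j-l}],
\]
where $\alpha_v$ is that of $\tau$. By \eqref{half}, the largest absolute value occurring here lies in $[q_v^{k-1},q_v^k)$. Hence $k'=k$.

The second factor is a non-zero element of the integral domain $\ZZ[q_v^\ZZ]$, over which $\ZZ[\CC^\times]$ is free. It can therefore be cancelled, so $\alpha'_v=\alpha_v$ for almost all $v$. If $k<n$, we conclude by applying Theorem \ref{main thm} to $\tau$. If $k=n$, then $\tau$ and $\tau'$ are characters and there is a single twist class.
\end{proof}

\subsection{Lapid's work on endoscopic packets revisited} \label{revisited}
The $L$-packet defined by $\pi$ is called endoscopic if $\pi\otimes\eta\s\pi$ for some Hecke character $\eta\neq1$. The packets induced from elliptic tori, studied in \cite{lap}, are those for which $\eta$ can be taken of order $n$. We obtain a uniform bound also when $\eta$ has order $n/2$.

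We use cyclic automorphic induction in the following form \cite{ac, he12}. Let $\eta$ have order $k$, and let $K/F$ be the cyclic extension it defines. If $\pi\in\cA_n(F)$ satisfies $\pi\otimes\eta\s\pi$, then $\pi=\AI_{K/F}(\tau)$ for some $\tau\in\cA_{n/k}(K)$. The base change of $\pi$ to $K$ is the isobaric sum of the $k$ conjugates of $\tau$. We include a proof of the following standard consequence.

\begin{lm} \label{self twists}
An isobaric automorphic representation of $\GL_l$ over a number field is fixed by at most $l^2$ Hecke characters.
\end{lm}

\begin{proof}
Let $X$ be the group of these characters. It is killed by $l$, as one sees from central characters.

Suppose first that the representation is cuspidal, and argue by induction on $l$. If $X\neq1$, choose $\eta\in X$ of prime order $p$, with associated extension $K$. Composition with the norm from $K$ has kernel of order $p$ on $X$. Its image permutes the $p$ cuspidal constituents of the base change, and the stabilizer of one of them has order at most $(l/p)^2$. Thus $|X|\leq p\cdot p\cdot(l/p)^2=l^2$.

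In general, take a cuspidal constituent, of degree $l_0$. Its $X$-orbit has at most $l/l_0$ members, and its stabilizer has order at most $l_0^2$.
\end{proof}

We also use two theorems of Ramakrishnan \cite[Theorems M and 4.1.2]{ram}. For $\tau_1,\tau_2\in\cA_2(K)$, the tensor product $\tau_1\boxtimes\tau_2$ exists as an isobaric representation of $\GL_4$. If $\tau_1\boxtimes\tau_1^\vee\s\tau_2\boxtimes\tau_2^\vee$, then $\tau_2$ is a twist of $\tau_1$. The analogous statements for $\GL_1$ are trivial.

\begin{thm} \label{uniform thm}
Let $n=mk$ with $m\in\{1,2\}$. Suppose that $\pi\in\cA_n(F)$ satisfies $\pi\otimes\eta\s\pi$ for a Hecke character $\eta$ of order $k$. Then
\[
\cM(\pi)\leq|\cF(\pi)|\leq16\,n^{16}.
\]
In particular, the global multiplicities of the endoscopic cuspidal $L$-packets of $\SL_4$, over all number fields, are bounded by an absolute constant.
\end{thm}

\begin{proof}
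Let $K/F$ be the extension defined by $\eta$, and let $g$ generate $\Gal(K/F)$. Choose a representative $\pi'$ of each class in $\cF(\pi)$. For a sufficiently large finite set $S$,
\[
L^S(s,(\pi'\otimes\eta)\times\pi'^\vee)=L^S(s,(\pi\otimes\eta)\times\pi^\vee).
\]
The right-hand side has a pole at $s=1$. By \cite{js}, we get $\pi'\otimes\eta\s\pi'$. So we may choose $\tau'\in\cA_m(K)$ with $\pi'=\AI_{K/F}(\tau')$.

Consider the isobaric representation of $\GL_{n^2}(\A_K)$ given by
\[
\Sigma=\mathop{\boxplus}_{0\leq j,l<k}\;(\tau')^{g^j}\boxtimes(\tau'^\vee)^{g^l}.
\]
At almost every place $w\mid v$ of $K$, its parameter is the restriction of $\Ad\vp'_v\s\Ad\vp_v$. By strong multiplicity one for isobaric representations \cite{js}, the multiset of cuspidal constituents of $\Sigma$ does not depend on $\pi'$.

Attach to $\pi'$ the pair
\[
\big(\tau'\boxtimes\tau'^\vee,\ \tau'\boxtimes(\tau'^\vee)^g\big).
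\]
Each entry is an isobaric sum of between one and four of the constituents of $\Sigma$, and $\Sigma$ has at most $n^2$ constituents. So there are at most $n^8$ possibilities for each entry, and at most $n^{16}$ for the pair. It remains to show that each pair arises from at most $16$ classes.

Fix $\pi'$, and suppose that $\pi''=\AI_{K/F}(\tau'')$ gives the same pair. Equality of the first entries shows that $\tau''\s\tau'\otimes\xi$ for a Hecke character $\xi$ of $K$. Equality of the second entries then says that $\xi/\xi^g$ fixes $\tau'\boxtimes(\tau'^\vee)^g$. By Lemma \ref{self twists}, there are at most $16$ possibilities for $\xi/\xi^g$.

If $\xi_1/\xi_1^g=\xi_2/\xi_2^g$, then $\xi_1/\xi_2$ is Galois invariant. Since $K/F$ is cyclic, $\xi_1/\xi_2=\chi\circ\mathrm{N}_{K/F}$ for a Hecke character $\chi$ of $F$. Hence
\[
\AI_{K/F}(\tau'\otimes\xi_1)\s\AI_{K/F}(\tau'\otimes\xi_2)\otimes\chi.
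\]
Thus $\xi/\xi^g$ determines $[\pi'']$, and the bound follows.

For $n=4$, a non-trivial group of self-twists is killed by $4$ and so contains an element of order $2$. This gives the last assertion.
\end{proof}

\begin{rem}
The constant in Theorem \ref{uniform thm} is far from optimal. What makes it uniform is that the adjoint lifting of $\pi$ becomes automorphic over $K$, with constituents from which $\tau$ can be recovered. We have no substitute for this when $\pi$ is an arbitrary cuspidal representation and $n\geq4$. There the uniform part of Lapid's conjecture remains open.
\end{rem}

\appendix
\section{Examples} \label{examples}

\begin{exa}
Let $F=\QQ$, and let $\pi$ be generated by a Hecke--Maass cusp form for $\SL_n(\ZZ)$ with spectral parameters $\nu_1,\dots,\nu_n$. Put $T=1+\max_{j,l}|\nu_j-\nu_l|$. Here $R(\pi)$ is empty. By Theorem \ref{thm 1}(1), $R(\pi')$ is empty for all $[\pi']\in\cF(\pi)$. Every character of $\prod_p\ZZ_p^\times$ extends to a Hecke character of $\QQ$, so each such class contains a representation of level one. Since $C(\pi\times\pi^\vee)\ll T^{n(n-1)}$, Theorem \ref{main thm} gives $\cM(\pi)\ll_{n,\epsilon}T^{n^3+\epsilon}$.
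\end{exa}

\begin{exa}
This example follows Blasius \cite{bla}. Let $n$ be an odd prime, and let $L/F$ be a Galois extension whose group $H$ is the Heisenberg group of order $n^3$ and exponent $n$. The group $H$ has $n-1$ irreducible representations $\rho_1,\dots,\rho_{n-1}$ of dimension $n$, distinguished by their central characters. Each is induced from a character of a normal subgroup of index $n$, and so corresponds to some $\pi_j\in\cA_n(F)$.

In every $\rho_j$, a central element acts by a scalar, and a non-central element has each $n$-th root of unity as a simple eigenvalue. So the $\pi_j$ are twists of one another at every finite place unramified in $L$. They are not twists of one another globally, because the centre of $H$ consists of commutators, and twisting does not change the action of a commutator. Thus
\[
n-1\leq\cM(\pi_1)\leq16\,n^{16},
\]
the upper bound being Theorem \ref{uniform thm} with $m=1$.

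Suppose that the decomposition group at a finite place $v$ is all of $H$. The same argument shows that the $\pi_{j,v}$ define $n-1$ distinct $L$-packets of $\SL_n(F_v)$. All of them are supercuspidal and have $n^2$ members, in agreement with Theorem \ref{thm 1}. So that theorem cannot be strengthened to an equality of local packets.
\end{exa}

\end{document}
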